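\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{AF-Embeddings with Conditional Expectations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a separable $C^*$-algebra is the range of a conditional expectation on an AF-algebra if and only if it is nuclear and AF-embeddable.  The expectation can be taken to be faithful.  We also show that in any separable, simple, unital $C^*$-algebra, every nuclear unital subalgebra is approximately unitarily equivalent to the range of a faithful conditional expectation, which can be chosen to preserve a given extremal trace.
\end{abstract}

\section*{Introduction}

By a lemma of Milutin (see \cite{Milutin, Pelczynski}), every compact metric space $X$ is the image of the Cantor set under a map which admits an averaging operator.  In other words, $C(X)$ embeds into a commutative AF-algebra as the range of a conditional expectation.  The embedding has to be chosen with care.  The inclusion $C[0,1] \subseteq C(\{0,1\}^{\mathbb{N}})$ given by binary expansions has no conditional expectation, as the first digit would be sent to a continuous function equal to $0$ on $[0,\frac12)$ and to $1$ on $(\frac12,1]$.  Kirchberg found a purely infinite counterpart of Milutin's lemma: a separable $C^*$-algebra is the range of a conditional expectation on the Cuntz algebra $\mathcal{O}_2$ if and only if it is nuclear (see \cite{KirchbergICM} and \cite[Section 6.3]{Rordam}).  Here we solve the corresponding problem for AF-algebras.

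The range of a conditional expectation on an AF-algebra is necessarily nuclear and AF-embeddable.  Beginning with the work of Pimsner and Voiculescu \cite{PimsnerVoiculescu}, AF-embeddings have been found for large classes of $C^*$-algebras, notably by Ozawa \cite{Ozawa}, Gabe \cite{Gabe}, and Schafhauser \cite{SchafhauserSimple}; a recent account is \cite{SchafhauserSurvey}.  These theorems do not provide expectations.  In the other direction, Kirchberg \cite{KirchbergCAR} factored the identity map of any separable, unital, nuclear $C^*$-algebra through $M_{2^\infty}$ by unital completely positive maps, but the map into $M_{2^\infty}$ is not multiplicative in general.  Particular non-commutative examples having both an embedding and an expectation come from finite group actions.  Among them are Blackadar's non-AF fixed point algebra in $M_{2^\infty}$ \cite{Blackadar} and the irrational rotation algebras, whose crossed products by the flip are AF by a theorem of Bratteli and Kishimoto \cite{BratteliKishimoto}.  Our first result is that the two necessary conditions are always sufficient.

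\begin{theorem}\label{MainTheorem}
The following conditions on a separable $C^*$-algebra $A$ are equivalent:
\begin{enumerate}
  \item $A$ embeds into an AF-algebra as the range of a faithful conditional expectation;
  \item $A$ embeds into an AF-algebra as the range of a conditional expectation;
  \item $A$ is nuclear and AF-embeddable.
\end{enumerate}
\end{theorem}

For instance, (1) holds for the cone over every separable nuclear $C^*$-algebra, since these cones are AF-embeddable \cite{Ozawa}.  It holds for the $C^*$-algebra of a countable graph exactly when no loop has an entrance, since graph algebras are nuclear and this condition characterizes their AF-embeddability \cite{SchafhauserGraph}.  We do not address the question of Blackadar and Kirchberg \cite{BlackadarKirchberg} whether every separable, nuclear, quasidiagonal $C^*$-algebra satisfies (3).

Theorem \ref{MainTheorem} comes from a perturbation result in which the ambient algebra need not be AF, or even exact.  Recall that a $C^*$-algebra is \emph{primitive and antiliminal} when it has a faithful irreducible representation whose image contains no non-zero compact operator.  All simple, unital, infinite dimensional $C^*$-algebras have this property.

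\begin{theorem}\label{Primitive}
Let $B$ be a separable, unital, primitive, antiliminal $C^*$-algebra and let $A \subseteq B$ be a nuclear $C^*$-subalgebra containing the unit.  Then the inclusion is approximately unitarily equivalent to an embedding $\varphi: A \rightarrow B$ for which there is a faithful conditional expectation $B \rightarrow \varphi(A)$.
\end{theorem}

So if $B$ is separable, simple, unital, and nuclear, the ranges of unital conditional expectations on $B$ are, up to isomorphism, exactly its nuclear unital subalgebras.  This applies to each UHF-algebra and to the Jiang-Su algebra, as well as to $\mathcal{O}_2$.

When $B$ has a faithful trace, one would like the expectation to preserve it.  This is a much more rigid requirement.  A subalgebra has at most one such expectation, namely the restriction of the orthogonal projection between the $L^2$-spaces, and this projection need not map $B$ into the subalgebra.  Nevertheless, it does so after a perturbation.

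\begin{theorem}\label{Tracial}
Let $B$ be a separable, unital $C^*$-algebra with a faithful extremal tracial state $\tau$ and let $A \subseteq B$ be a nuclear $C^*$-subalgebra containing the unit.  Then the inclusion is approximately unitarily equivalent to an embedding $\varphi: A \rightarrow B$ for which there is a $\tau$-preserving conditional expectation $B \rightarrow \varphi(A)$.
\end{theorem}

The binary expansion example shows that in Theorems \ref{Primitive} and \ref{Tracial} it is necessary to move $A$ (take $B = M_{2^\infty}$, with diagonal $C(\{0,1\}^{\mathbb{N}})$) and that some hypothesis on $B$ is needed (take $B = C(\{0,1\}^{\mathbb{N}})$).  None of the three theorems assumes the Universal Coefficient Theorem (UCT).  When it does hold, we get the following strengthening of \cite[Theorems A and B]{SchafhauserSimple}.

\begin{corollary}\label{UCTCorollary}
Let $A$ be a separable, unital, nuclear $C^*$-algebra satisfying the UCT and let $\tau$ be a faithful tracial state on $A$.  Then there are a simple, unital AF-algebra $B$ with a unique trace and a trace-preserving embedding $A \rightarrow B$ whose image is the range of a trace-preserving conditional expectation.  If $A = C^*_r(\Gamma)$ for a countable amenable group $\Gamma$ and $\tau$ is the canonical trace, then $B$ can be taken to be the universal UHF-algebra.
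\end{corollary}

\section*{Approximate Expectations}

AF-algebras are separable by convention, and we abbreviate (unital) completely positive to (u.)c.p.  A positive map is \emph{faithful} if it kills no non-zero positive element.  If $\varphi: A \rightarrow B$ is a unital $*$-homomorphism and $E: B \rightarrow A$ is a u.c.p.\ map with $E \varphi = \id_A$, then $\varphi E$ is a conditional expectation onto $\varphi(A)$.  All of our expectations will be produced in this form.  When $A \subseteq B$, we say $\varphi$ is \emph{approximately unitarily equivalent} to the inclusion if there are unitaries $w_n \in B$ with $\|w_n a w_n^* - \varphi(a)\| \rightarrow 0$ for all $a \in A$.

A unital $C^*$-algebra $A$ is nuclear if and only if $\id_A$ is a point-norm limit of maps $\gamma \alpha$, where $\alpha: A \rightarrow M_d$ and $\gamma: M_d \rightarrow A$ are u.c.p.  If $A \subseteq B$, then $\alpha$ extends to $B$ by Arveson's theorem, so there are u.c.p.\ maps $B \rightarrow A$ which almost fix any given finite subset of $A$.  The difficulty is to make a sequence of these approximate expectations converge.  We refer to \cite{BrownOzawa} for the basic theory of c.p.\ maps and nuclearity.

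For an element $x$ and a finite subset $F$ of a $C^*$-algebra, put
\[ \|[x, F]\| = \max_{a \in F} \|xa - ax\|. \]
The following lifting lemma is standard.

\begin{lemma}\label{Lifting}
Let $q: D \rightarrow Q$ be a surjective $*$-homomorphism of unital $C^*$-algebras and let $F \subseteq D$ be finite.  If $h \in Q$ is self-adjoint and $\|[h, q(F)]\| < \varepsilon$, then $e^{ih}$ lifts to a unitary $u \in D$ with $\|[u, F]\| < \varepsilon$.
\end{lemma}

\begin{proof}
Take a self-adjoint lift $k$ of $h$ and an approximate unit $(e_\lambda)$ of $\ker q$ which is quasicentral in $D$.  The elements $k_\lambda = (1 - e_\lambda) k (1 - e_\lambda)$ lift $h$, and $\limsup_\lambda \|[k_\lambda, F]\| \leq \|[h, q(F)]\|$.  As $\|[e^{ik_\lambda}, F]\| \leq \|[k_\lambda, F]\|$, we may take $u = e^{ik_\lambda}$ for large $\lambda$.
\end{proof}

Three known results will be needed.  Theorem \ref{Voiculescu} is Voiculescu's theorem (see \cite{Voiculescu} and \cite[Section 1.7]{BrownOzawa}).  Theorem \ref{Popa} is due to Popa (see \cite{PopaFree} and \cite[Theorem 0.1]{PopaIndependence}).  Theorem \ref{Fock} is the Fock space model for free semicircular elements, in the operator-valued form studied by Shlyakhtenko \cite{Shlyakhtenko}: the $\ell_p$ are creation operators on the full Fock module of the Hilbert $M$-bimodule $L^2(M)^m \otimes M$, and $\Phi$ is the vacuum expectation.

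\begin{theorem}\label{Voiculescu}
Let $H$ and $K$ be separable Hilbert spaces and let $B \subseteq \mathbb{B}(H)$ be a separable $C^*$-algebra which contains $1$ and contains no non-zero compact operator.  For every u.c.p.\ map $\theta: B \rightarrow \mathbb{B}(K)$ there are isometries $V_n: K \rightarrow H$ with $\|V_n^* x V_n - \theta(x)\| \rightarrow 0$ for all $x \in B$.  If $\theta$ is a faithful representation whose image contains no non-zero compact operator, the $V_n$ can be taken to be unitary.
\end{theorem}

\begin{theorem}\label{Popa}
Let $M$ be a $\mathrm{II}_1$ factor and let $M^\omega$ be its tracial ultrapower along a free ultrafilter $\omega$ on $\mathbb{N}$.  For every countably generated von Neumann subalgebra $N \subseteq M^\omega$, there is a diffuse abelian von Neumann subalgebra of $M^\omega$ which is free from $N$.
\end{theorem}

\begin{theorem}\label{Fock}
Let $(M, \tau)$ be a tracial von Neumann algebra and let $m \geq 1$.  There are a $C^*$-algebra $\mathcal{T}$ containing $M$ unitally, elements $\ell_1, \ldots, \ell_m \in \mathcal{T}$, and a conditional expectation $\Phi: \mathcal{T} \rightarrow M$ such that
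\begin{equation}\label{FockRelations}
 \ell_p^* x \ell_q = \delta_{pq} \tau(x) 1 \qquad \text{and} \qquad \Phi(x \ell_p y) = \Phi(y \ell_p^* x) = 0 \tag{$*$}
\end{equation}
for all $x \in M$ and $y \in \mathcal{T}$.  With respect to the state $\tau \Phi$, the elements $\ell_p + \ell_p^*$ form a free family of standard semicircular elements which is free from $M$.
\end{theorem}

We will also use the following consequence of the Hahn-Banach theorem: if $S$ is a convex subset of a Banach space $X$, then each point of $X$ in the weak$^*$ closure of $S$ in $X^{**}$ lies in the norm closure of $S$.

Finally, if $D$ is unital and primitive, then $D \otimes M_{2^\infty}$ is primitive and antiliminal.  Indeed, a tensor product of faithful irreducible representations of the two factors is faithful and irreducible.  If its image contained a non-zero compact operator, then slicing by a suitable vector functional would give a non-zero compact operator in the image of $M_{2^\infty}$.

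\section*{Proof of Theorems \ref{MainTheorem} and \ref{Primitive}}

The plan is to improve an approximate expectation by moving $A$ slightly, while keeping the values of the map almost unchanged on a large finite subset of $B$.  The first lemma makes one such move.  What matters is that the size of the move does not depend on $G$ or $\varepsilon$.  The use of an irreducible representation to find almost central unitaries, followed by an intertwining argument, is modelled on the work of Kishimoto, Ozawa, and Sakai on pure states \cite{KOS}.

\begin{lemma}\label{Move}
Let $B$ be as in Theorem \ref{Primitive}, let $C$ be a separable, unital, nuclear $C^*$-algebra, and let $\theta_0, \theta_1: B \rightarrow C$ be u.c.p.  Let $U \subseteq B$ be a finite set of unitaries, and suppose that for each $a \in U$ there is a unitary $c_a \in C$ with $\|\theta_i(a) - c_a\| < \delta$ for $i = 0, 1$.  Then for every finite set $G \subseteq B$ and $\varepsilon > 0$, there are a unitary $u \in B$ and a u.c.p.\ map $\theta: B \rightarrow C$ such that $\|[u, U]\| < 13 \sqrt{\delta}$ and
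\[ \|\theta(x) - \theta_0(x)\| < \varepsilon, \qquad \|\theta(u x u^*) - \theta_1(x)\| < \varepsilon \qquad (x \in G). \]
\end{lemma}

\begin{proof}
Represent $B$ faithfully and irreducibly on a separable Hilbert space $H$, with no non-zero compact operators.  Choose u.c.p.\ maps $\alpha: C \rightarrow M_d$ and $\gamma: M_d \rightarrow C$ with $\|\gamma\alpha(y) - y\| < \varepsilon/2$ for $y \in \theta_0(G) \cup \theta_1(G)$.  By Stinespring's theorem, $\alpha = W^* \sigma(\cdot) W$ for a unital representation $\sigma$ of $C$ on a separable Hilbert space $K$ and an isometry $W: \mathbb{C}^d \rightarrow K$.  Theorem \ref{Voiculescu}, applied to $\sigma\theta_0 \oplus \sigma\theta_1$, gives isometries $V_0, V_1: K \rightarrow H$ with orthogonal ranges such that
\[ \|V_i^* x V_i - \sigma\theta_i(x)\| < \varepsilon/2 \quad \text{and} \quad \|V_i^* a V_i - \sigma(c_a)\| < \delta \]
for $x \in G$, $a \in U$, and $i = 0, 1$.  For $a \in U$, we have
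\[ \|a V_i - V_i \sigma(c_a)\|^2 = \|2 - 2 \operatorname{Re}(\sigma(c_a)^* V_i^* a V_i)\| < 2\delta. \]
Hence the isometry $V = (V_0 - V_1)/\sqrt{2}$ satisfies $\|a V \sigma(c_a)^* - V\| < 2\sqrt{\delta}$, and the projection $P = VV^*$ satisfies $\|[P, U]\| < 4\sqrt{\delta}$.  Also, $e^{i \pi P} = 1 - 2P$ and $(1 - 2P) V_0 = V_1$.

Let $D$ be the $C^*$-algebra of bounded sequences in $B$ which converge $*$-strongly on $H$.  It contains $B$ as the constant sequences, and the limit map $D \rightarrow \mathbb{B}(H)$ is surjective by Kaplansky's density theorem.  So Lemma \ref{Lifting} gives unitaries $u_n \in B$ converging $*$-strongly to $1 - 2P$ with $\|[u_n, U]\| < 4\pi\sqrt{\delta} < 13\sqrt{\delta}$.  Since $W$ has finite rank, $u_n^* V_0 W \rightarrow V_1 W$ in norm.

Define $\theta(x) = \gamma(W^* V_0^* x V_0 W)$.  For $x \in G$ and $i = 0, 1$,
\[ \|\gamma(W^* V_i^* x V_i W) - \theta_i(x)\| < \varepsilon/2 + \|\gamma\alpha\theta_i(x) - \theta_i(x)\| < \varepsilon. \]
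As $\theta(u_n x u_n^*) \rightarrow \gamma(W^* V_1^* x V_1 W)$ in norm, $u = u_n$ works for large $n$.
\end{proof}

Iterating Lemma \ref{Move} with $C = A$ already produces an expectation.  To get a faithful one, we let the maps take values in a larger algebra $C$, in which they can detect the norm of any element of $B$.  We build $C$ from a Bernoulli shift, a device also used in \cite{ORS}.

\begin{lemma}\label{Bernoulli}
Every separable, unital, nuclear $C^*$-algebra $A$ is a unital subalgebra of a separable, nuclear, primitive, antiliminal $C^*$-algebra $C$ which has a faithful conditional expectation $E_C: C \rightarrow A$.
\end{lemma}

\begin{proof}
Let $D = A \otimes M_2$, let $\beta$ be the shift on $D^{\otimes \mathbb{Z}}$, and put
\[ C = (D^{\otimes \mathbb{Z}} \rtimes_\beta \mathbb{Z}) \otimes M_{2^\infty}. \]
Then $C$ is separable and nuclear.  Place $A$ in the copy of $D$ indexed by $0$.  The canonical expectation onto $D^{\otimes \mathbb{Z}}$ is faithful, as are the slice maps given by faithful states, and composing such maps gives $E_C$.  It remains to show that the crossed product is primitive.

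Choose a countable set $S$ of at least two pure states of $D$ whose GNS representations have a faithful direct sum.  Choose a sequence $(\chi_k)_{k \in \mathbb{Z}}$ in $S$ in which every finite word in $S$ occurs infinitely often, and let $\pi$ be the GNS representation of the pure state $\chi = \bigotimes_k \chi_k$.  Suppose $\pi$ is equivalent to $\pi\beta^n$ for some $n \neq 0$.  By Kadison's transitivity theorem, $\chi \beta^n = \chi \circ \Ad w$ for a unitary $w \in D^{\otimes \mathbb{Z}}$.  The copy of $d \in D$ in position $k$ asymptotically commutes with $w$ as $|k| \rightarrow \infty$, so $\chi_{k+n}(d) - \chi_k(d) \rightarrow 0$ for all $d \in D$.  This is impossible, because $(\chi_k, \chi_{k+n})$ equals a fixed pair of distinct states for infinitely many $k$.

Thus the irreducible representations $\pi\beta^n$ are mutually inequivalent.  An operator commuting with the regular representation of the crossed product induced from $\pi$ is therefore diagonal with scalar entries, and it is a scalar since it commutes with the shift.  So this representation is irreducible.  Since every word occurs in $(\chi_k)$, the representation $\bigoplus_n \pi\beta^n$ is faithful on each finite tensor power of $D$, and hence on $D^{\otimes \mathbb{Z}}$.  The regular representation induced from it is faithful and is a multiple of the one induced from $\pi$.  So the latter is faithful too.
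\end{proof}

\begin{lemma}\label{Norming}
Let $A \subseteq C$ be as in Lemma \ref{Bernoulli}, let $B$ be as in Theorem \ref{Primitive}, and let $\psi: A \rightarrow B$ be a unital embedding.  Given a finite set $F \subseteq A$, $\delta > 0$, and a positive element $b \in B$ of norm one, there is a u.c.p.\ map $\theta: B \rightarrow C$ such that $\|\theta(b)\| > 1/2$ and $\|\theta\psi(a) - a\| < \delta$ for $a \in F$.
\end{lemma}

\begin{proof}
We may assume $1 \in F$.  Represent $B$ on $H$ and $C$ on $K$, faithfully, irreducibly, and with no non-zero compact operators.  By Theorem \ref{Voiculescu}, there is a unitary $W: K \rightarrow H$ with $\|W^* \psi(a) W - a\| < \delta/2$ for $a \in F$.  Put $T = W^* b W$ and choose a vector state $f$ on $\mathbb{B}(K)$ with $f(T) > 1/2$.  Consider the convex set
\[ S = \big\{ \big( (\Theta(a))_{a \in F}, f(\Theta(T)) \big) : \Theta: \mathbb{B}(K) \rightarrow C \text{ is c.p.} \big\} \subseteq C^F \oplus \mathbb{C}. \]
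We claim that $((a)_{a \in F}, f(T))$ is in the norm closure of $S$.

Identify $\mathbb{B}(K)$ with $C^{**} z$ for a central projection $z \in C^{**}$.  The normal extension of $f|_C$ to $C^{**}$ is then $y \mapsto f(yz)$.  Given a finite rank projection $Q \in \mathbb{B}(K)$ and u.c.p.\ maps $\alpha: \mathbb{B}(K) \rightarrow M_d$ and $\gamma: M_d \rightarrow C$, define
\[ \Lambda: \mathbb{B}(K) \rightarrow C^{**}z \oplus C^{**}(1 - z), \qquad \Lambda(x) = Q x Q \oplus \gamma\alpha(x)(1 - z). \]
Each summand factors through a matrix algebra by c.p.\ maps.  A c.p.\ map from a matrix algebra into $C^{**}$ is a point-weak$^*$ limit of c.p.\ maps into $C$, by Kaplansky's theorem applied to its Choi matrix.  So the same is true of $\Lambda$, and $((\Lambda(a))_{a \in F}, f(QTQ))$ is in the weak$^*$ closure of $S$.  Now let $Q$ increase to $1$ and, using the nuclearity of $C$, let $\gamma\alpha$ tend to the identity on $C$.  Then $\Lambda(a) \rightarrow a$ weak$^*$ and $f(QTQ) \rightarrow f(T)$.  The claim follows from the Hahn-Banach theorem.

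Thus there are c.p.\ maps $\Theta_n: \mathbb{B}(K) \rightarrow C$ with $\Theta_n(a) \rightarrow a$ in norm for $a \in F$ and $f(\Theta_n(T)) \rightarrow f(T)$.  Since $\Theta_n(1) \rightarrow 1$, we may conjugate by $\Theta_n(1)^{-1/2}$ and assume the $\Theta_n$ are unital.  Take $\theta(x) = \Theta_n(W^* x W)$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Primitive}]
Let $C$ and $E_C$ be given by Lemma \ref{Bernoulli}.  Fix a dense sequence $(b_n)$ in the set of positive elements of $B$ of norm one.  Fix increasing finite sets $G_n \subseteq B$ with dense union and $b_n \in G_n$, and increasing finite sets $U_n$ of unitaries in $A$ whose union spans a dense subspace.  We will construct embeddings $\varphi_n: A \rightarrow B$, each unitarily equivalent to the inclusion, and u.c.p.\ maps $\theta_{n,j}: B \rightarrow C$ for $1 \leq j \leq n$ such that, for all $a \in U_n$, $x \in G_n$, and $j \leq n$,
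\begin{enumerate}
  \item[(a)] $\|\theta_{n,j}\varphi_n(a) - a\| < 4^{-n}$ and $\|\theta_{n,j}(b_j)\| > 1/2$;
  \item[(b)] $\|\varphi_{n+1}(a) - \varphi_n(a)\| < 13 \cdot 2^{-n}$ and $\|\theta_{n+1,j}(x) - \theta_{n,j}(x)\| < 2^{-n}$.
\end{enumerate}

Let $\varphi_1$ be the inclusion and obtain $\theta_{1,1}$ from Lemma \ref{Norming}.  Suppose $\varphi_n$ and the $\theta_{n,j}$ satisfy (a).  Lemma \ref{Norming} gives a u.c.p.\ map $\theta': B \rightarrow C$ with $\|\theta'\varphi_n(a) - a\| < 4^{-n-1}$ for $a \in U_{n+1}$.  Apply Lemma \ref{Move} to the two maps
\[ (\theta_{n,1}, \ldots, \theta_{n,n}), \ (\theta', \ldots, \theta') : B \rightarrow C \oplus \cdots \oplus C, \]
with $U = \varphi_n(U_n)$, $\delta = 4^{-n}$, and $G = G_n \cup \varphi_n(U_{n+1})$; the unitary attached to $\varphi_n(a)$ is $(a, \ldots, a)$.  We obtain a unitary $u \in B$ and a u.c.p.\ map $(\theta_{n+1,1}, \ldots, \theta_{n+1,n})$.  Put $\varphi_{n+1} = \Ad u \circ \varphi_n$.  Then $\theta_{n+1,j}$ is within $\varepsilon$ of $\theta_{n,j}$ on $G_n$, and $\theta_{n+1,j}\varphi_{n+1}$ is within $\varepsilon$ of $\theta'\varphi_n$ on $U_{n+1}$.  So if $\varepsilon$ is small enough, (b) holds, and (a) holds at stage $n + 1$ for $j \leq n$.  Finally, obtain $\theta_{n+1,n+1}$ from Lemma \ref{Norming} applied to $\varphi_{n+1}$ and $b_{n+1}$.  This completes the construction.

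By (b), the $\varphi_n$ converge point-norm to a unital embedding $\varphi$, and for each $j$ the $\theta_{n,j}$ converge point-norm to a u.c.p.\ map $\theta_{\infty,j}: B \rightarrow C$.  By (a), $\theta_{\infty,j} \varphi(a) = a$ for all $a \in A$ and $\|\theta_{\infty,j}(b_j)\| \geq 1/2$.  Hence
\[ E = \sum_{j=1}^\infty 2^{-j} E_C \theta_{\infty,j} : B \rightarrow A \]
is u.c.p.\ and $E\varphi = \id_A$.  If $b \in B$ is positive and has norm one, pick $j$ with $\|b - b_j\| < 1/2$.  Then $\theta_{\infty,j}(b) \neq 0$, and since $E_C$ is faithful, $E(b) \neq 0$.  So $\varphi E$ is a faithful conditional expectation onto $\varphi(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
Clearly (1) implies (2).  AF-algebras are nuclear and nuclearity passes to ranges of conditional expectations, so (2) implies (3).

Assume (3).  The unitization $\tilde{A}$ is a unital subalgebra of a unital AF-algebra $B_0$.  Represent $B_0$ faithfully and unitally on a separable Hilbert space $H$ and let $B_1 = B_0 + \mathbb{K}(H)$, which is primitive.  If $D \subseteq B_0$ is a finite dimensional unital subalgebra, then every finite rank projection is dominated by a finite rank projection $Q$ commuting with $D$, and $D + Q\mathbb{B}(H)Q$ is a finite dimensional $C^*$-algebra.  It follows that $B_1$ is AF.  Thus $B = B_1 \otimes M_{2^\infty}$ is a primitive, antiliminal AF-algebra containing $\tilde{A}$ unitally.

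Theorem \ref{Primitive} gives an embedding $\varphi: \tilde{A} \rightarrow B$ and a faithful conditional expectation $B \rightarrow \varphi(\tilde{A})$.  The expectation is a $\varphi(\tilde{A})$-bimodule map and $A$ is an ideal of $\tilde{A}$, so it restricts to a faithful conditional expectation from $\overline{\varphi(A) B \varphi(A)}$ onto $\varphi(A)$.  Hereditary subalgebras of AF-algebras are AF \cite{Elliott}, and (1) follows.
\end{proof}

\section*{Proof of Theorem \ref{Tracial}}

Fix $A \subseteq B$ and $\tau$ as in Theorem \ref{Tracial}, and view $B$ inside its weak closure $M$ in the GNS representation of $\tau$.  Since $\tau$ is extremal, $M$ is a finite factor.  The theorem is trivial when $M$ is finite dimensional, so we assume $M$ is a $\mathrm{II}_1$ factor.

This time the approximate expectations will be weak$^*$ limits of inner automorphisms, so they preserve $\tau$ automatically.  Free independence will force their values to be close to $A$ in norm.  We begin with a version of the completely positive approximation property which is symmetric with respect to $\tau$.  For an element $\xi = \sum_i a_i \otimes b_i$ of the algebraic tensor product $A \odot A$, define
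\[ \xi^\sharp = \sum_i b_i^* \otimes a_i^* \qquad \text{and} \qquad \eta_\xi(x) = \sum_{i,j} \tau(a_i^* x a_j) \, b_i^* b_j \quad (x \in A). \]
Let $\mathcal{S}$ be the convex cone of finite sums of maps $\eta_\xi$ with $\xi = \xi^\sharp$.

\begin{lemma}\label{Symmetric}
The identity map of $A$ is in the point-norm closure of $\mathcal{S}$.
\end{lemma}

\begin{proof}
Let $\overline{\mathcal{S}}$ be the point-weak$^*$ closure of $\mathcal{S}$ among the maps $A \rightarrow A^{**}$.  It is a convex cone, and by the Hahn-Banach theorem it suffices to show $\id_A \in \overline{\mathcal{S}}$.  Extend $\tau|_A$ to a normal trace on $A^{**}$ and let $z$ be its support, a central projection.  We will show that both $x \mapsto xz$ and $x \mapsto x(1 - z)$ belong to $\overline{\mathcal{S}}$.

For any $\xi \in A \odot A$, the tensors $\xi_+ = (\xi + \xi^\sharp)/\sqrt{2}$ and $\xi_- = i(\xi - \xi^\sharp)/\sqrt{2}$ are fixed by $\sharp$, and the parallelogram law gives
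\[ \eta_\xi + \eta_{\xi^\sharp} = \eta_{\xi_+} + \eta_{\xi_-} \in \mathcal{S}. \]
The formula for $\eta_\xi$ also makes sense for $\xi \in A^{**} \odot A^{**}$.  Approximating the $a_i$ and $b_i$ by bounded, $*$-strongly convergent nets in $A$, we see that
\begin{equation}\label{Bidual}
 \eta_\xi + \eta_{\xi^\sharp} \in \overline{\mathcal{S}} \qquad \text{for all } \xi \in A^{**} \odot A^{**}. \tag{$**$}
\end{equation}

Let $D$ be a finite dimensional unital subalgebra of $A^{**}z$ with matrix units $e^{(l)}_{ij}$, and put
\[ \xi_l = \tau(e^{(l)}_{11})^{-1/2} \sum_i e^{(l)}_{i1} \otimes e^{(l)}_{1i}. \]
Then $\xi_l^\sharp = \xi_l$ and $\sum_l \eta_{\xi_l}(x) = E_D(xz)$, where $E_D$ is the $\tau$-preserving expectation of $A^{**}z$ onto $D$.  By \eqref{Bidual}, the map $x \mapsto E_D(xz)$ is in $\overline{\mathcal{S}}$.  Since $A$ is nuclear, $A^{**}z$ is hyperfinite by Connes' theorem \cite{Connes}.  Letting $D$ run through an increasing sequence with weak$^*$ dense union, we find that $x \mapsto xz$ is in $\overline{\mathcal{S}}$.

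Next, given $\xi = \sum_i a_i \otimes b_i \in A \odot A$, let $\zeta = \sum_i a_i \otimes b_i(1 - z)$.  Then $\eta_\zeta(x) = \eta_\xi(x)(1 - z)$, while $\eta_{\zeta^\sharp} = 0$ because $\tau$ vanishes on $A^{**}(1 - z)$.  By \eqref{Bidual}, the map $x \mapsto \eta_\xi(x)(1 - z)$ is in $\overline{\mathcal{S}}$.  So it only remains to approximate $\id_A$ in the point-norm topology by finite sums of maps $\eta_\xi$, with no symmetry condition on $\xi \in A \odot A$.

By nuclearity, it is enough to approximate $\gamma\alpha$ for c.p.\ maps $\alpha: A \rightarrow M_d$ and $\gamma: M_d \rightarrow A$.  Taking the square root of its Choi matrix expresses $\gamma$ as a finite sum of maps $(t_{ij}) \mapsto \sum_{i,j} t_{ij} b_i^* b_j$ with $b_i \in A$.  The map $\alpha$ corresponds to the positive functional $(x_{ij}) \mapsto \sum_{i,j} \alpha(x_{ij})_{ij}$ on $M_d(A)$.  As $\tau$ is faithful, $M_d(A)$ acts faithfully on $L^2(A, \tau)^d$, so this functional is a weak$^*$ limit of finite sums of vector functionals given by vectors in $A^d$.  That is, $\alpha$ is a point-norm limit of finite sums of maps $x \mapsto (\tau(a_i^* x a_j))_{i,j}$ with $a_i \in A$.  The composition of a map of this form with a summand of $\gamma$ is $\eta_\xi$ for $\xi = \sum_i a_i \otimes b_i$, and the proof is complete.
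\end{proof}

Call a linear map $\theta: M \rightarrow A$ \emph{smoothing} if it is a finite sum of maps $x \mapsto \tau(xy) a$ with $y \in M$ and $a \in A$.  Such a map is continuous from the weak$^*$ topology to the norm topology.  Fix a free ultrafilter $\omega$ on $\mathbb{N}$.

\begin{lemma}\label{Smoothing}
For every finite set $F \subseteq A$ and $\varepsilon > 0$, there are a u.c.p.\ map $\Psi: M \rightarrow M$, a smoothing map $\theta: M \rightarrow A$, and unitaries $u_k \in B$ such that
\begin{enumerate}
  \item $\|\Psi - \theta\| < \varepsilon$;
  \item $\|[u_k, F]\| < \varepsilon$ for all $k$;
  \item $\Psi(x) = \lim_{k \rightarrow \omega} u_k^* x u_k$ in the weak$^*$ topology for all $x \in M$.
\end{enumerate}
In particular, $\tau\Psi = \tau$ and $\|\Psi(a) - a\| \leq \varepsilon$ for $a \in F$.
\end{lemma}

\begin{proof}
Consider $\eta = \sum_{p=1}^m \eta_{\xi_p} \in \mathcal{S}$, where $\xi_p = \xi_p^\sharp = \sum_i a_{p,i} \otimes b_{p,i}$.  In the algebra $\mathcal{T}$ of Theorem \ref{Fock}, put
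\[ L = \sum_{p,i} a_{p,i} \ell_p b_{p,i} \qquad \text{and} \qquad s = L + L^* = \sum_{p,i} a_{p,i} (\ell_p + \ell_p^*) b_{p,i}. \]
The last equality holds because $\xi_p = \xi_p^\sharp$.  By \eqref{FockRelations}, $L^* a L = \eta(a)$ for $a \in A$.  Using Lemma \ref{Symmetric}, let $\eta$ tend to $\id_A$ in the point-norm topology.  Then $\|L\|^2 = \|\eta(1)\| \rightarrow 1$, and for each $a \in A$,
\[ \|aL - La\|^2 = \|\eta(a^*a) - \eta(a^*)a - a^*\eta(a) + a^*\eta(1)a\| \rightarrow 0. \]
Applying this to $a$ and $a^*$ for $a \in F$ gives $\|[s, F]\| \rightarrow 0$.

Now fix $n$ and expand $s^n$ into words in $L$ and $L^*$.  Since $\|L^*L - 1\| \rightarrow 0$, deleting a factor $L^*L$ from a word changes it by an amount tending to $0$.  Repeated deletions reduce each word to the form $L^i (L^*)^j$, and by \eqref{FockRelations}, $\Phi(L^i (L^*)^j) = 0$ unless $i = j = 0$.  The number of words which reduce to the empty word is the $n$th moment of the standard semicircle law $\mu$.  Since $\|s\|$ is eventually at most $3$, polynomial approximation shows that for each real $t$,
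\[ \Big\| \Phi(e^{its}) - \int e^{it\lambda} \, d\mu(\lambda) \, 1 \Big\| \rightarrow 0. \]
The integral tends to $0$ as $t \rightarrow \infty$ by the Riemann-Lebesgue lemma.  So we may choose first $t$ and then $\eta$ so that $v = e^{its}$ satisfies
\[ \|\Phi(v)\|^2 < \varepsilon \qquad \text{and} \qquad \|[ts, F]\| < \varepsilon. \]
Fix these choices and define $\Psi(x) = \Phi(v^* x v)$ for $x \in M$.

To prove (1), let $\mathcal{P} \subseteq \mathcal{T}$ be the $*$-algebra generated by $A$ and the $\ell_p$.  The relation $\ell_p^* a \ell_q = \delta_{pq}\tau(a)1$ lets us write any element of $\mathcal{P}$ as a sum of words in which no $\ell_p^*$ is to the left of an $\ell_q$.  Hence each $w \in \mathcal{P}$ has the form
\[ w = d + \sum_i a_i \ell_{p_i} y_i + r, \]
where $d, a_i \in A$, $y_i \in \mathcal{P}$, and $r$ is a sum of terms $y \ell_p^* a$ with $y \in \mathcal{P}$ and $a \in A$.  By \eqref{FockRelations}, $\Phi(w) = d$, and in particular $\Phi(\mathcal{P}) \subseteq A$.  Also by \eqref{FockRelations}, $\Phi(yr) = \Phi(r^*y) = 0$ for every $y \in \mathcal{T}$, and for $x \in M$,
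\[ \Phi(w^* x w) = d^* x d + \sum_{i,j} \delta_{p_i p_j} \tau(a_i^* x a_j) \Phi(y_i^* y_j). \]
The sum on the right defines a smoothing map $\theta$, and
\[ \|\Psi - \theta\| \leq (1 + \|w\|) \|v - w\| + \|\Phi(w)\|^2. \]
Since $v$ is in the norm closure of $\mathcal{P}$, we can choose $w$ so that (1) holds.

For (2) and (3), apply Theorem \ref{Popa} $m$ times to find a free family of standard semicircular elements $s_1, \ldots, s_m \in M^\omega$ which is free from $M$.  These elements have the same joint moments with $M$ as the elements $\ell_p + \ell_p^*$.  The trace $\tau_\omega$ on $M^\omega$ is faithful, so $\|y\| = \lim_n \tau_\omega((y^*y)^n)^{1/2n}$ for $y \in M^\omega$.  It follows that there is a $*$-homomorphism
\[ \rho: C^*(M, \ell_1 + \ell_1^*, \ldots, \ell_m + \ell_m^*) \rightarrow M^\omega \]
which fixes $M$, sends $\ell_p + \ell_p^*$ to $s_p$, and satisfies $\tau_\omega \rho = \tau\Phi$.  The element $s$ lies in its domain, and $\|[\rho(ts), F]\| < \varepsilon$.  The quotient map $\ell^\infty(\mathbb{N}, B) \rightarrow M^\omega$ is surjective by Kaplansky's theorem.  So by Lemma \ref{Lifting}, $\rho(v)$ is represented by a sequence of unitaries $u_k \in B$ satisfying (2).  For $x, y \in M$,
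\[ \lim_{k \rightarrow \omega} \tau(u_k^* x u_k y) = \tau_\omega(\rho(v^* x v y)) = \tau(\Psi(x) y). \]
The functionals $\tau(\,\cdot\, y)$ are norm dense in the predual of $M$, so (3) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tracial}]
Fix a dense sequence $(a_n)$ in $A$ and increasing finite subsets $G_n$ of the unit ball of $B$ whose union is dense in that ball.  We will choose finite sets $F_n \subseteq A$ and unitaries $w_n \in B$, starting with $F_1 = \{a_1\}$ and $w_1 = 1$.  As soon as $F_n$ is chosen, we let $\Psi_n$, $\theta_n$, and $(u_{n,k})_k$ be given by Lemma \ref{Smoothing} for $F_n$ and $\varepsilon = 2^{-n}$.

Given $F_n$ and $w_n$, set
\[ F_{n+1} = F_n \cup \{a_{n+1}\} \cup \theta_n(w_n^* G_n w_n). \]
This determines $\Psi_{n+1}$ and $\theta_{n+1}$.  Since $\theta_{n+1}$ is weak$^*$-to-norm continuous, there is a $k$ such that $u = u_{n,k}$ satisfies
\[ \|\theta_{n+1}(u^* y u) - \theta_{n+1}\Psi_n(y)\| < 2^{-n} \qquad (y \in w_n^* G_n w_n). \]
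Put $w_{n+1} = w_n u$.

Define $\varphi_n: A \rightarrow B$ and $E_n: B \rightarrow M$ by
\[ \varphi_n(a) = w_n a w_n^* \qquad \text{and} \qquad E_n(x) = \Psi_n(w_n^* x w_n). \]
For $a \in F_n$, we have $\|\varphi_{n+1}(a) - \varphi_n(a)\| = \|u a u^* - a\| < 2^{-n}$.  So the $\varphi_n$ converge point-norm to a unital embedding $\varphi$ with $\tau\varphi = \tau|_A$.  Now let $x \in G_n$ and $y = w_n^* x w_n$.  In the list
\begin{gather*}
 \Psi_{n+1}(u^* y u), \quad \theta_{n+1}(u^* y u), \quad \theta_{n+1}\Psi_n(y), \quad \Psi_{n+1}\Psi_n(y), \\
 \Psi_{n+1}\theta_n(y), \quad \theta_n(y), \quad \Psi_n(y),
\end{gather*}
each term is within $2^{-n}$ of the next.  For the second step this is the choice of $u$, for the fifth it holds because $\theta_n(y) \in F_{n+1}$, and the others follow from Lemma \ref{Smoothing}(1).  The first term is $E_{n+1}(x)$ and the last is $E_n(x)$.  Hence $\|E_{n+1}(x) - E_n(x)\| \leq 6 \cdot 2^{-n}$, and the u.c.p.\ maps $E_n$ converge point-norm to a u.c.p.\ map $E: B \rightarrow M$.

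For every $x \in B$, the element $E_n(x)$ is within $2^{-n}\|x\|$ of $\theta_n(w_n^* x w_n) \in A$, so $E(B) \subseteq A$.  Each $E_n$ preserves $\tau$, and thus so does $E$.  Finally,
\[ E\varphi(a) = \lim_{n \rightarrow \infty} E_n\varphi_n(a) = \lim_{n \rightarrow \infty} \Psi_n(a) = a \]
for $a \in \bigcup_n F_n$, and hence for all $a \in A$.  Therefore $\varphi E$ is a $\tau$-preserving conditional expectation of $B$ onto $\varphi(A)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{UCTCorollary}]
By \cite[Theorem A]{SchafhauserSimple}, a separable, exact $C^*$-algebra which satisfies the UCT and has a faithful amenable trace admits a trace-preserving embedding into a simple, unital AF-algebra $B$ with a unique trace.  This applies to $(A, \tau)$, since nuclear $C^*$-algebras are exact and all of their traces are amenable.  By \cite[Theorem B]{SchafhauserSimple}, for a countable amenable group $\Gamma$ there is a trace-preserving embedding of $C^*_r(\Gamma)$ into the universal UHF-algebra.  In both cases the trace on $B$ is faithful and extremal, and so the embedding is unital.  Now apply Theorem \ref{Tracial}, noting that approximately unitarily equivalent embeddings induce the same trace on $A$.
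\end{proof}

\end{document}
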